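\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\A{\mathbb A}\def\T{\mathbb T}
\def\O{\mathcal O}\def\M{\mathcal M}\def\K{\mathcal K}
\def\G{\mathcal G}\def\F{\mathcal F}\def\cS{\mathcal S}
\def\Ne{\mathcal N}\def\vt{\vartheta}\def\we{{\rm w}}
\def\ev{{\rm ev}}\def\vir{{\rm vir}}\def\ct{c_{\rm top}}
\def\Ell{{\rm Ell}}\def\Attr{{\rm Attr}^f}\def\Stab{{\rm Stab}}
\def\la{\langle}\def\ra{\rangle}

\title{Broken orbits and stable envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

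\begin{document}

\begin{abstract}
We give a geometric formula for the elliptic and the K-theoretic stable
envelopes of a smooth quasi-projective variety with a torus action. An
attracting set is completed by a stack of broken orbits, which carries a
virtual class and boundary divisors. The stable envelope is the push-forward
of a twisted class of this stack. The twist is a product of theta functions
in elliptic cohomology and the round-up of a $\Q$-divisor in K-theory. No
symplectic form and no presentation as a quotient is used, and the fixed
points need not be isolated. For a cotangent bundle with isolated fixed
points we show that the elliptic stable envelopes are the Borisov--Libgober
classes of the Bia{\l}ynicki-Birula cells.
\medskip

\noindent{\it Keywords}: Stable envelope; elliptic class;
Bia{\l}ynicki-Birula decomposition; weighted blow-up; virtual class.
\end{abstract}
\maketitle

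The attracting sets of a torus action are rarely closed, because a family of
orbits can break into a chain of orbits. Stable envelopes \cite{MO,O1,AO} are
canonical classes which extend an attracting set across its boundary. They are
defined by axioms. For a symplectic resolution the cohomological envelope also
has a geometric description, as a limit of attracting sets in a deformation.
Okounkov points out in \cite[\S1.1]{O2} that this argument is not available in
K-theory or in elliptic cohomology. There, general existence is proved by
solving an interpolation problem \cite{O2}, and the known formulas depend on
special structure, such as a presentation as a GIT quotient \cite{AO,COZZ}.
\medskip

Another line of work looks for stable envelopes among the characteristic
classes of singular spaces. For flag varieties these are the motivic Chern
classes \cite{FRW,AMSS} and the Borisov--Libgober elliptic classes
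\cite{RW,KRW}. Koncki and Weber \cite{KW} went beyond the homogeneous case in
K-theory. For a projective manifold $M$ with finitely many fixed points they
resolve the closure of a cell and twist its motivic Chern class by the
round-up of a boundary divisor. They prove two of the three axioms for $T^*M$,
and the third under a regularity assumption. All these constructions take
place on the base $M$, so they apply only to cotangent bundles.
\medskip

We show that a formula of this shape holds for any smooth quasi-projective $X$
in which the union of the attracting sets is closed. This is the generality in
which stable envelopes are defined in \cite{O2}. The resolution is replaced by
a canonical Deligne--Mumford stack $\M$. A point of $\M$ is a chain of
$\C^*$-orbits which starts in a given fixed component $F_0$ and ends at a
marked point. The end point defines a proper map $\ev:\M\to X$. The stack has
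a virtual class, and the chains broken at a component $F_i$ form a virtual
divisor $D_i$.

\begin{theorem*}[see Theorem \ref{thm:ell}]
For every attractive line bundle, with K\"ahler variables included, the
elliptic stable envelope is equal to
$$\ev^\vir_*\prod_i\frac{\vt(D_i+z_i)}{\vt(z_i)}\,.$$
\end{theorem*}

In the polarized case the $z_i$ are explicit linear forms in the K\"ahler
variables and $h$, see \eqref{eq:z}. In K-theory the slope determines a
$\Q$-divisor $\Delta$ supported on $\partial\M=\sum D_i$.

\begin{theorem*}[see Theorem \ref{thm:K} and Corollary \ref{cor:qs}]
For a generic slope the K-theoretic stable envelope, whenever it exists, is
the class of the complex
$$R\ev_*\,\O^\vir_\M\big(\lceil\Delta\rceil-\partial\M\big)\,.$$
It exists for every quasi-symmetric action of a torus of any rank. The Newton
inclusion then holds for the complex itself, before any cancellation in
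K-theory.
\end{theorem*}

In particular, the entries of the wall-crossing matrices are Euler
characteristics of spaces of broken orbits (Corollary \ref{cor:wall}).
Finally we return to cotangent bundles, where the virtual class can be traded
for an ordinary resolution of singularities.

\begin{theorem*}[see Theorem \ref{thm:cot}]
Let $M$ be a projective manifold with finitely many fixed points, whose
Bia{\l}ynicki-Birula cells form a stratification satisfying Whitney's
condition A. Then the elliptic stable envelopes of $T^*M$ are the
Borisov--Libgober classes of the cells.
\end{theorem*}

The hypothesis on the cells is the one needed to define the envelopes of
$T^*M$. Nothing else is assumed about the singularities of their closures.
\medskip

Several ingredients come from earlier work. Existence and uniqueness of
elliptic envelopes, and the induction over fixed components, are due to
Okounkov \cite{O2}. What we add is a correspondence which performs the
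inductive step. It is cut out of Drinfeld's interpolation space \cite{DG},
which was related to window functors in \cite{BDF}. Broken trajectories are
classical in Morse theory, and Knutson \cite{Kn} used chains of orbits to
obtain orbifold resolutions of Richardson varieties. Lemma \ref{lem:window}
realizes the windows of \cite{HL,BFK} by Orlov's truncation \cite{Or}; for the
toric case compare \cite{CIJS}. Zonotope windows for quasi-symmetric
representations appear in \cite{SV,HLS}. Categorical stable envelopes have
been announced by Halpern-Leistner, Maulik and Okounkov, see \cite{O2,COZZ}.
The change of periods in \S\ref{sec:comparison} is borrowed from Liu's proof
of the rigidity theorems \cite{Liu}.

\tableofcontents

\section{Notation}

\subsection{Bia{\l}ynicki-Birula cells}\label{sec:cells}
Let $X$ be a smooth quasi-projective complex variety with an action of a torus
$\T$. We fix a subtorus $\A\subset\T$ and a cocharacter $\sigma:\C^*\to\A$ with
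$X^\sigma=X^\A$, and we write $t\cdot x$ for $\sigma(t)x$. For a component
$F\subset X^\A$ let
$$X^+_F=\{x\;|\;\lim_{t\to0}t\cdot x\in F\}\,,\qquad
X^-_F=\{x\;|\;\lim_{t\to\infty}t\cdot x\in F\}\,.$$
The normal bundle splits as $N_F=N_F^+\oplus N_F^-$ according to the sign of
the $\sigma$-weights. By \cite{BB} the limit maps $X_F^\pm\to F$ are affine
fibrations, with fibres $\A$-equivariantly isomorphic to those of $N_F^\pm$.
As in \cite{O2}, we assume throughout that {\it the union $X^+$ of all the
$X_F^+$ is closed in $X$}.

Choose a fixed component and an ample linearized bundle $L$. Number the
components by integers $j\le m$ so that the $\sigma$-weight of $L$ weakly
decreases, the chosen component is $F_0$, and it is the last one with its
weight. We write $X_j^\pm$ and $N_j^\pm$ for the objects attached to $F_j$. A
nonconstant orbit can go from $F_j$ to $F_i$ only if $j<i$. The sets
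$$U_i=X\setminus\bigcup\nolimits_{j>i}X_j^+\,,\qquad
U_0\subset U_1\subset\dots\subset U_m=X$$
are open, $X_i^+$ is closed in $U_i$, and $X_i^-\setminus F_i\subset U_{i-1}$.

Let $\Gamma\subset X_0^+$ be the preimage of a smooth closed $\T$-invariant
subvariety of $F_0$, and let $N_\Gamma$ be its normal bundle in $U_0$. By
$\Attr$ we denote the smallest closed invariant subset of $X$ which contains
$\Gamma$ and, together with any fixed point, all the points attracted to it.

We will construct the envelope of $\Gamma$. If $F_0$ is a point, then
$\Gamma=X_0^+$. In general the stable envelope is a correspondence. It is
obtained by applying our results to $X\times F_0$ and the diagonal of
$F_0\times F_0$.

\subsection{Weights and Newton polytopes}
The $\A$-weight of a fractional line bundle $s$ on $F_j$ is denoted by
$\we_j(s)$. For $\alpha\in K_\T(F_j)$ let $\Ne(\alpha)$ be the convex hull of
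the $\A$-weights occurring in $\alpha$. We set $eu(V)=\lambda_{-1}(V^*)$. Then
$\Ne(eu(N_j^-))$ is the Minkowski sum of the segments $[0,-w]$ over the
weights $w$ of $N_j^-$. Its image under $\sigma$ is $[0,\eta_j]$, where
$$\eta_j=-\la\sigma,\we_j(\det N_j^-)\ra\ge0\,.$$
The support function of a polytope $Q$ is
$h_Q(\lambda)=\max\la\lambda,Q\ra$. Restrictions and fibres of complexes are
derived. The weights of a complex are those of its cohomology.

\subsection{Elliptic cohomology}\label{sec:ell}
We use Grojnowski's theory \cite{Gr,Ga}. Let $E=\C/\Lambda$ with
$\Lambda=\Z+\tau\Z$, and let $\vt$ be the odd theta function with
$\vt'(0)=1$. Put $E_\T={\rm Hom}(\C^*,\T)\otimes E$ and
$\mathfrak t={\rm Lie}\,\T$. For $\xi\in E_\T$ let $\T_\xi$ be the common
kernel of the characters which vanish at $\xi$. For a $\T$-variety $Y$ we set
$Y^\xi=Y^{\T_\xi}$. For an equivariant bundle $V$ we denote by $V^\xi$ the
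$\T_\xi$-fixed part of $V_{|Y^\xi}$.

The elliptic cohomology of $Y$ is a coherent sheaf of $\Z/2$-graded algebras
on $E_\T$ with the stalks
$$H_\xi(Y)=H^*_\T(Y^\xi;\C)\otimes_{\C[\mathfrak t]}\O_{\mathfrak t,0}\,.$$
The spectrum of its even part is denoted by $\Ell_\T(Y)$. It is functorial in
the pair $(\T,Y)$. An equivariant line bundle, or a divisor, defines a map
$\Ell_\T(Y)\to E$, which we denote by the same letter. For a map $z$ to $E$
let $\Theta(z)=z^*\O_E([0])$, with its section $\vt(z)$. This extends
multiplicatively to the Thom bundles $\Theta(V)$ of virtual bundles $V$. The
Poincar\'e bundle is
$$\mathcal P(u,z)=\Theta(u+z)\otimes\Theta(u)^{-1}\otimes\Theta(z)^{-1}.$$

Near $\xi$ we trivialize $\Theta(V)$ by the Thom class of $V^\xi$. A section
of $\Theta(V)$ then becomes a family of germs $\alpha_\xi\in H_\xi(Y)$, and
$\vt(V)$ has the germs $\ct(V^\xi)$. For $\xi'=\xi+a$ with
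$a\in\mathfrak t$ small, $Y^{\xi'}$ is the zero set of the vector field $a$ on
$Y^\xi$. The germ $\alpha_{\xi'}$ is the translate by $a$ of
\begin{equation}\label{eq:germs}
(\alpha_\xi)_{|Y^{\xi'}}\big/\ct(V^\xi-V^{\xi'})\,.
\end{equation}
Let $f:Y\to X$ be a proper map of smooth varieties, $T_f=TY-f^*TX$, and let
$\cS$ be a line bundle on $\Ell_\T(X)$. The push-forward $f_*$ sends sections
of $f^*\cS\otimes\Theta(T_f)$ to sections of $\cS$. On germs it is the Gysin
map of $Y^\xi\to X^\xi$. Its compatibility with \eqref{eq:germs} is the
Atiyah--Bott localization formula.

We need the same operation for an orbifold $B=[P/G]$, where $P$ is a smooth
$\T\times G$-variety and the torus $G$ acts with finite stabilizers. The
scheme $\Ell_\T(B):=\Ell_{\T\times G}(P)$ is finite over $E_\T$. A germ over
$\xi$ is a $\T$-equivariant class on
\begin{equation}\label{eq:sectors}
B^\xi=\bigsqcup_{u\in E_G}[P^{(\xi,u)}/G]\,.
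\end{equation}
Only finitely many pieces are nonempty. For $\xi=0$ they are the sectors
indexed by pairs of elements of the stabilizers, as in the orbifold elliptic
genus. Again $B^{\xi+a}$ is the zero set of $a$ on $B^\xi$, and the
localization formula holds for orbifolds. Hence for a proper map $f:B\to X$
the Gysin maps of $B^\xi\to X^\xi$ define $f_*$ as before.

\section{Definition of the stack of broken orbits}

\subsection{One fixed component}\label{sec:one}
Fix $i\ge1$. Let $\widehat P_i$ be the set of triples
$(x,y,t)\in U_i\times U_i\times\C$ such that
\begin{itemize}
\item either $t\neq0$ and $y=t\cdot x$,
\item or $t=0$ and $(x,y)\in X_i^+\times_{F_i}X_i^-$.
\end{itemize}
It is an open subset of Drinfeld's interpolation space of $U_i$. We use the
following facts from \cite[\S2]{DG}. The interpolation space of a smooth
variety $W$ is smooth over $\C$, with the special fibre
$\bigsqcup_FW_F^+\times_FW_F^-$. If $W$ is also affine, it is the closure of
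the graph of the action in $W\times W\times\C$. For example, for the weights
$a>0>-b$ on $\C^2$ it is parametrized by $x=(v_1,t^bv_2)$, $y=(t^av_1,v_2)$.

The torus $\T$ acts on $\widehat P_i$ diagonally, and an additional $\C^*$
acts by
$$g(x,y,t)=(x,\,g\cdot y,\,gt)\,.$$
Define
$$P_i=\{(x,y,t)\in\widehat P_i\;|\;y\in U_{i-1}\}\,,\qquad B_i=[P_i/\C^*]\,.$$
The coordinate $x$ descends to a map $p_i:B_i\to U_i$. The coordinate $y$ is
equivariant with respect to $({\rm id},\sigma):\T\times\C^*\to\T$. Hence it
defines a map
$$q_i:[B_i/\T]\to[U_{i-1}/\T]\,.$$

\begin{lemma}\label{lem:blowup}
$B_i$ is a smooth Deligne--Mumford stack, $D_i=\{t=0\}$ is a smooth divisor,
and $p_i$ is proper. Moreover $B_i\setminus D_i=p_i^{-1}(U_{i-1})=U_{i-1}$, and
on this set both $p_i$ and $q_i$ are the identity.
\end{lemma}

\begin{proof}
The action of $\C^*$ is free for $t\ne0$, with the slice $t=1$. For $t=0$ the
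point $y$ is not fixed, so the stabilizers are finite. It remains to prove
properness near $X_i^+$.

Cover $F_i$ by $\sigma$-invariant affine open sets
$W={\rm Spec}\,R\subset U_i$ which meet $F_i$ and no other fixed component.
They cover $X_i^+$ as well. The points having a limit in $W$ form a closed
subset of $W$, which is open in the irreducible set $X_i^+\cap W$. So the two
sets coincide. It follows that $\{x\in W\}\subset\widehat P_i$ is the
interpolation space of $W$.

Let $R_d$ be the space of functions with $f(t\cdot x)=t^{-d}f(x)$. The
coordinate ring of the closure of the graph is generated by $R$, $t$ and the
spaces $t^{-d}R_d$ for $d>0$. This is the extended Rees algebra
$\bigoplus_{d\in\Z}I_dt^{-d}$ of the ideals $I_d=R\cdot R_{\ge d}$. The
condition $y\notin X_i^+$ removes the zeros of
$\bigoplus_{d>0}I_dt^{-d}$. Therefore $p_i^{-1}(W)$ is the stack-theoretic Proj
of $\bigoplus_{d\ge0}I_d$. It is a weighted blow-up of $X_i^+\cap W$, and it is
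proper over $W$.
\end{proof}

Thus, by means of $q_i$, every equivariant object on $U_{i-1}$ extends
canonically to a weighted blow-up of $U_i$.

\subsection{All fixed components}

\begin{definition}
The {\it stack of broken orbits} is
$$\M=\big[\,\Gamma\times_{U_0}P_1\times_{U_1}P_2\times\dots
\times_{U_{m-1}}P_m\,\big/\,(\C^*)^m\,\big]\,.$$
The fibre product consists of the sequences $(x_0,\dots,x_m;t_1,\dots,t_m)$
with $x_0\in\Gamma$ and $(x_i,x_{i-1},t_i)\in P_i$. The element
$(g_1,\dots,g_m)$ sends $t_i$ to $g_it_i$ and $x_j$ to
$(g_{j+1}\cdots g_m)\cdot x_j$. We set $\ev=x_m$.
\end{definition}

If $t_i\ne0$, then $x_{i-1}$ and $x_i$ lie on the same orbit. If $t_i=0$, then
the orbit of $x_{i-1}$ ends at the point of $F_i$ where the orbit of $x_i$
begins.

We regard the fibre products as derived ones and denote the structure sheaf by
$\O^\vir_\M$. It is bounded, since all the factors and bases are smooth. Let
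$\O(D_i)$ be the line bundle given by the character $g_i$. It has the section
$t_i$, which may vanish on a whole component of $\M$. We put
$\partial\M=\sum D_i$. The virtual relative tangent bundle of $\ev$ is
$$T_\ev=\sum\nolimits_iT_{p_i}-x_0^*N_\Gamma\,.$$
Stopping after $i$ steps we obtain $\ev_i:\M_i\to U_i$, where $\M_0=\Gamma$ and
\begin{equation}\label{eq:step}
\M_i=[(\M_{i-1}\times_{U_{i-1}}P_i)/\C^*]\,.
\end{equation}

\begin{proposition}\label{prop:proper}
$\M$ is a Deligne--Mumford stack, $\M\setminus\partial\M=\Gamma$, the map $\ev$
is proper and its image lies in $\Attr$.
\end{proposition}

\begin{proof}
By \eqref{eq:step} the map $\M_i\to B_i$ is the base change of $\ev_{i-1}$
along $q_i$. The first three claims follow from Lemma \ref{lem:blowup} by
induction. If $x_{i-1}\in\Attr$, then the closure of its orbit lies in
$\Attr$, and hence so does $x_i$.
\end{proof}

Define $\M^\xi$ by the formula \eqref{eq:sectors}. Each of its pieces is again
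a torus quotient of a fibre product of smooth varieties over smooth varieties.
Refined intersection with the diagonals \cite[Ch.~6, 8]{Fu} gives an
equivariant class $[\M^\xi]^\vir$. For a section $\alpha$ of
$\ev^*\cS\otimes\Theta(T_\ev)$ we denote by $\ev_*^\vir\alpha$ the family of
germs
$$\ev_*\big(\alpha_\xi\cap[\M^\xi]^\vir\big)\in H_\xi(X)\,.$$

\section{Axioms of stable envelopes}

For a slope $s\in Pic(X)\otimes\Q$ we set
\begin{gather*}
\nu_j=\we_j(s)-\we_0(s)
+\tfrac12\big(\we_j(\det N_j^-)-\we_0(\det N_0^-)\big)\,,\\
\nabla_j=\Ne(eu(N_j^-))+\nu_j\,.
\end{gather*}
The slope is {\it generic} if $\nu_j$ is not integral whenever $j>0$ and $F_j$
meets $\Attr$.

\begin{definition}\label{def:K}
A K-theoretic stable envelope of $\Gamma$ is a class $\alpha\in K_\T(X)$ with
the following properties.
\begin{enumerate}
\item {\it Support.} $\alpha$ vanishes outside $\Attr$.
\item {\it Normalization.} $\alpha_{|U_0}=[\O_\Gamma]$.
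\item {\it Newton inclusion.} $\Ne(\alpha_{|F_j})\subset\nabla_j$ for all $j>0$.
\end{enumerate}
\end{definition}

No polarization is involved here. If $X$ has a polarization $T^{1/2}$, then
the envelope of \cite{O1,KW} is obtained by using the slope
$s-\frac12\det T^{1/2}$ and multiplying by a signed line bundle from $F_0$.
\medskip

Following \cite{O2}, a line bundle $\cS$ on $\Ell_\T(X)$ is {\it attractive}
if each
$$\cS_j=\cS_{|F_j}\otimes\Theta(N_j^-)^{-1}$$
has degree zero along the orbits of $E_\A$ in $\Ell_\T(F_j)$. We fix such a
bundle together with an isomorphism $\cS_{|\Gamma}\simeq\Theta(N_\Gamma)$. The
push-forward of $1$ is then a section $[\Gamma]$ of $\cS$ on $U_0$. For the
correspondence on $X\times F_0$ one takes
$\cS\boxtimes(\cS_0^{-1}\otimes\Theta(TF_0))$, and the isomorphism is
canonical.

\begin{definition}
An elliptic stable envelope of $\Gamma$ is a section of $\cS$, defined over a
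dense open $\sigma(E)$-invariant subset of $E_\T$, which vanishes outside
$\Attr$ and is equal to $[\Gamma]$ on $U_0$.
\end{definition}

The envelopes of \cite{AO,O2} have these properties. We treat the K\"ahler
variables as equivariant variables of a factor of $\T$ which acts trivially.

\section{Choice of the boundary twist}

In K-theory we put
\begin{equation}\label{eq:Delta}
c_i=\la\sigma,\nu_i\ra\,,\qquad\Delta=-\sum_{i=1}^mc_iD_i\,,\qquad
k_i=\lceil-c_i\rceil-1\,,
\end{equation}
so that $\lceil\Delta\rceil-\partial\M=\sum k_iD_i$.
\medskip

The elliptic twist requires more care. Let
$\mu:\Ell_\T(F_i)\times E\to\Ell_\T(F_i)$ be the translation by $\sigma(u)$,
$u\in E$. The bundle $\cS_i\otimes\mu^*\cS_i^{-1}$ has degree zero along $E$
and is trivial on $u=0$. Hence there is a unique map $z_i:\Ell_\T(F_i)\to E$
such that
\begin{equation}\label{eq:zi}
\cS_i\otimes\mu^*\cS_i^{-1}\simeq\mathcal P(u,z_i)\,.
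\end{equation}
Line bundles of degree zero are translation invariant, so $z_i$ is
$\sigma(E)$-invariant.

Let $\Omega\subset E_\T$ be the complement of the images of the sets
$\{z_i=0\}$, $i\ge1$. We assume that $\Omega$ is nonempty. As in \cite{O2},
this is achieved by one K\"ahler variable $\zeta$. Indeed, normalize $L$ to
have weight zero on $F_0$. Then the factor $\mathcal P(L,\zeta)$ adds a nonzero
multiple of $\zeta$ to every $z_i$.

In the situation of \cite{AO} we have $TX=T^{1/2}+\C_h\otimes(T^{1/2})^*$ and
$\cS=\Theta(T^{1/2})\otimes\bigotimes_j\mathcal P(L_j,\zeta_j)$. Since
$N_i^-=T^{1/2}_{<0}+\C_h\otimes(T^{1/2}_{>0})^*$ on $F_i$, the correspondence
has the parameters
\begin{equation}\label{eq:z}
z_i=\gamma_0-\gamma_i\,,\qquad
\gamma_i=h\,\la\sigma,\we_i(\det T^{1/2}_{>0})\ra
+\sum\nolimits_j\zeta_j\,\la\sigma,\we_i(L_j)\ra\,.
\end{equation}

On $\Ell_{\T\times\C^*}(\widehat P_i)$ consider the line bundle
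$$\mathcal H_i=x^*\cS\otimes y^*\cS^{-1}\otimes\Theta(T_{p_i})\,,\qquad
T_{p_i}=T\widehat P_i-1-x^*TX\,.$$
The variety $\widehat P_i$ contains $\{t\ne0\}=U_i\times\C^*$ and
$F_i\times\C=\{(f,f,t)\}$. Their elliptic cohomology schemes are $\Ell_\T(U_i)$
and $\Ell_\T(F_i)\times E$.

\begin{proposition}\label{prop:kappa}
The bundle $\mathcal H_i$ is canonically trivial on $\Ell_\T(U_i)$. On
$\Ell_\T(F_i)\times E$ it is isomorphic to
$\Theta(u+z_i)\otimes\Theta(z_i)^{-1}$. Over $\Omega\times E$ it has a unique
section $\kappa_i$ which restricts to $1$ and to $\vt(u+z_i)/\vt(z_i)$
respectively.
\end{proposition}

\begin{proof}
On the slice $t=1$ we have $x=y$ and $T_{p_i}=0$. This gives the first claim.

Along $F_i\times0$ the tangent bundle of $\widehat P_i$ is the sum of
$TX_i^+$, $N_i^-$ and the $t$-direction. The additional $\C^*$ acts on these
trivially, through $\sigma$, and with weight one. On $F_i\times\C$ the map $y$
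induces $\mu$. So the restriction of $\mathcal H_i$ is
$$\cS\otimes\mu^*\cS^{-1}\otimes\mu^*\Theta(N_i^-)\otimes\Theta(N_i^-)^{-1}
\otimes\Theta(u)=\cS_i\otimes\mu^*\cS_i^{-1}\otimes\Theta(u)\,.$$
The second claim follows from \eqref{eq:zi}. We normalize this isomorphism so
that on $u=0$ it agrees with the first trivialization.

The subvariety $F_i\times\C$ is transverse to the divisor $\{t=0\}$, and
$F_i\times0$ is an equivariant deformation retract of this divisor. By the
Thom isomorphism the inclusion of pairs
$$(F_i\times\C,\,F_i\times\C^*)\subset(\widehat P_i,\,U_i\times\C^*)$$
is an isomorphism in elliptic cohomology. This yields a Mayer--Vietoris
sequence. Restriction to $u=0$ is surjective in every degree, so the sequence
is short exact:
$$0\to\O_{\Ell_{\T\times\C^*}(\widehat P_i)}\to
\O_{\Ell_\T(U_i)}\oplus\O_{\Ell_\T(F_i)\times E}\to\O_{\Ell_\T(F_i)}\to0\,.$$
Tensor it with $\mathcal H_i$. Both given sections equal $1$ on $u=0$, hence
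they glue uniquely.
\end{proof}

On $B_i$ the variable $u$ is the class of $D_i$, and we write
$\kappa_i=\vt(D_i+z_i)/\vt(z_i)$. If $z_i$ is pulled back from $E_\T$, as in
\eqref{eq:z}, this is literally true. Indeed, the same sequence then glues an
isomorphism $\mathcal H_i\simeq\Theta(u+z_i)\otimes\Theta(z_i)^{-1}$.

On $\M$ the product of the bundles $\mathcal H_i$ telescopes. Since
$x_0^*\cS\simeq\Theta(x_0^*N_\Gamma)$, the product $\prod\kappa_i$ is a section
of $\ev^*\cS\otimes\Theta(T_\ev)$.

\section{Broken orbits as stable envelopes}

\begin{theorem}\label{thm:ell}
The germs of
$$\ev_*^\vir\prod_{i=1}^m\frac{\vt(D_i+z_i)}{\vt(z_i)}$$
form a section of $\cS$ over $\Omega$. This section is the unique elliptic
stable envelope of $\Gamma$.
\end{theorem}

In K-theory we use the following condition on the polytopes. It is a one-sided
analogue of attractiveness.
\begin{itemize}
\item[$(\ast)$] If an orbit going from $F_j$ to $F_i$ is fixed pointwise by a
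cocharacter $\lambda$ of $\A$, then
$h_{\nabla_j}(\lambda)\le h_{\nabla_i}(\lambda)$.
\end{itemize}

\begin{theorem}\label{thm:K}
For an arbitrary slope let
$\K=R\ev_*\,\O_\M^\vir(\lceil\Delta\rceil-\partial\M)$.
\begin{enumerate}
\item[(a)] The class $[\K]$ satisfies the support and normalization axioms. If
the slope is generic, then any stable envelope of $\Gamma$ equals $[\K]$.
\item[(b)] If $(\ast)$ holds, then all the $\A$-weights of the complex
$\K_{|F_i}$ belong to $\nabla_i$. In particular $[\K]$ is a stable envelope.
\end{enumerate}
\end{theorem}

The action is {\it quasi-symmetric} if, for every fixed component $F$, the
$\A$-weights of $N_F$ lying on any line through the origin add up to zero.
This holds if $N_F$ is self-dual as a representation of $\A$, for example if
$X$ has an invariant symplectic form or a polarization.

\begin{corollary}\label{cor:qs}
For a quasi-symmetric action $[\K]$ is a stable envelope for every slope.
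\end{corollary}

\begin{proof}
The centre of $\nabla_j$ is $\we_j(s)+v$, where $v$ does not depend on $j$. By
quasi-symmetry the sums of $|\la\lambda,w\ra|$ over the weights of $N_j^-$ and
of $N_j^+$ are equal. Hence
$$h_{\nabla_j}(\lambda)=\tfrac14\sum_{w\in N_{F_j}}|\la\lambda,w\ra|
+\la\lambda,\we_j(s)+v\ra\,.$$
This depends only on the $\lambda$-weights of $TX$ and $s$, which are locally
constant on $X^\lambda$. So $(\ast)$ holds with equality.
\end{proof}

\begin{example}[The projective line]
Let $X=T^*\mathbb P^1$, $F_0=0$, $F_1=\infty$, and let $\sigma$ be the standard
action. Near $F_1$ take the base coordinate $v$ and the fibre coordinate $v'$,
with the tangent weights $-a$ and $h+a$. Here $B_1=X$ and $t=v$, and $q_1$
sends $(v,v')$ to $(1,vv')$. Therefore $\M$ is given by the equation $vv'=0$,
that is $\M=\mathbb P^1\cup T_\infty^*\mathbb P^1$. For $T^{1/2}=T\mathbb P^1$
and $L_1=\O(1)$ formula \eqref{eq:z} gives $z_1=\zeta+h$. The restrictions of
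our two classes to $F_1$ are
$$\frac{\vt(h)\,\vt(\zeta+h-a)}{\vt(\zeta+h)}\qquad\text{and}\qquad
(1-e^{-h})\,e^{(\lfloor c_1\rfloor+1)a}\,.$$
\end{example}

\section{Normalization and support axioms}\label{sec:norm}

For a section $\alpha$ of $\cS$ on $U_{i-1}$, defined over $\Omega$, and for an
equivariant bounded coherent complex $\G$ on $U_{i-1}$ we set
$$\Phi_i(\alpha)=p_{i*}(q_i^*\alpha\cdot\kappa_i)\,,\qquad
\Phi_{i,k}(\G)=Rp_{i*}\big(q_i^*\G\otimes\O(kD_i)\big)\,.$$
The first formula makes sense because $\Omega$ is $\sigma(E)$-invariant and
$q_i^*\alpha\cdot\kappa_i$ is a section of $p_i^*\cS\otimes\Theta(T_{p_i})$. By
Lemma \ref{lem:blowup} and Proposition \ref{prop:kappa} both operations are
extensions to $U_i$:
\begin{equation}\label{eq:ext}
\Phi_i(\alpha)_{|U_{i-1}}=\alpha\,,\qquad\Phi_{i,k}(\G)_{|U_{i-1}}=\G\,.
\end{equation}

\begin{lemma}\label{lem:compose}
We have
$$\K=\Phi_{m,k_m}\cdots\Phi_{1,k_1}(\O_\Gamma)\,,\qquad
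\ev_*^\vir\prod\nolimits_i\kappa_i=\Phi_m\cdots\Phi_1[\Gamma]\,.$$
\end{lemma}

\begin{proof}
We prove the corresponding statements for $\M_i$ by induction. For complexes
the step consists of derived base change in \eqref{eq:step} and the projection
formula.

For germs fix $\xi\in\Omega$ and $u\in E$, and let $\xi'=\xi+\sigma(u)$. The
map $y:P_i^{(\xi,u)}\to U_{i-1}^{\xi'}$ is a map of smooth varieties. The part
of $\M_i^\xi$ indexed by $u$ is the quotient by $\C^*$ of the base change of
$\M_{i-1}^{\xi'}$ along $y$. Its virtual class is
$y^![\M_{i-1}^{\xi'}]^\vir$. The refined pull-back $y^!$ commutes with proper
push-forward and with cap products. Now multiply by $\kappa_i$, push forward
to $U_i^\xi$ and sum over $u$.
\end{proof}

\begin{lemma}\label{lem:vanish}
For $i\ge1$ the bundle $\cS_i$ has no nonzero section over a
$\sigma(E)$-invariant open subset of $\Omega$.
\end{lemma}

\begin{proof}
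Let $\beta$ be such a section. By \eqref{eq:zi}, $\mu^*\beta$ is a section of
$\cS_i\otimes\mathcal P(u,z_i)^{-1}$. On every fibre $E$ this bundle is
nontrivial of degree zero, so its direct image along $E$ vanishes. Hence
$\mu^*\beta=0$, and we set $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
By Lemma \ref{lem:compose} the germs form a section of $\cS$. It equals
$[\Gamma]$ on $U_0$ by \eqref{eq:ext}, and it vanishes outside $\Attr$ by
Proposition \ref{prop:proper}.

Uniqueness is proved as in \cite{O2}. The Gysin map of $X_i^+\subset U_i$ is
injective, because $\vt(N_i^-)$ is not a zero divisor. So the kernel of the
restriction of $\cS$ from $U_i$ to $U_{i-1}$ is $\cS_i$. By Lemma
\ref{lem:vanish}, two envelopes which agree on $U_{i-1}$ agree on $U_i$.
\end{proof}

The support and normalization axioms for $\K$ follow in the same way from
Proposition \ref{prop:proper}, Lemma \ref{lem:compose} and \eqref{eq:ext}.

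\section{Newton inclusion property}

We first bound the weights in the direction of $\sigma$. Fix $i\ge1$ and
$f\in F_i$. Let $N$ be the fibre of $X_i^-\to F_i$ over $f$, regarded as a
representation of $\A$ with the origin at $f$.

\begin{lemma}\label{lem:window}
The $\sigma$-weights of the fibre of $\Phi_{i,k}(\G)$ at $f$ lie in the
interval $[-k,\,-k+\eta_i-1]$.
\end{lemma}

\begin{proof}
The map $x:P_i\to U_i$ is transverse to $N$. Indeed, it is a submersion for
$t\ne0$, and it maps $\{t=0\}$ submersively to $X_i^+$, which meets $N$
transversely at $f$. The coordinates $(y,t)$ identify $x^{-1}(N)$ with
$(N\setminus0)\times\C$. By base change
\begin{align*}
C:=R\Gamma\big(N,\Phi_{i,k}(\G)\big)
&=\big(R\Gamma(N\setminus0,\G)\otimes t^{-k}\C[t]\big)^{\C^*}\\
&=\bigoplus\nolimits_{d\ge-k}R\Gamma(N\setminus0,\G)_d\,,
\end{align*}
where $d$ is the $\sigma$-weight. The restriction
$C\to R\Gamma(N\setminus0,\G)$ is the obvious inclusion. Thus $C$ has weights
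at least $-k$, while its local cohomology $C'$ at the origin has weights at
most $-k-1$. The fibre at $f$ is obtained by tensoring either $C$ or $C'$ with
the Koszul complex of the origin. The generators of that complex have weights
in $[0,\eta_i]$, and both bounds follow.
\end{proof}

By \eqref{eq:Delta} we have $-k_i=\lfloor c_i\rfloor+1$. Therefore
\begin{equation}\label{eq:interval}
\text{the $\sigma$-weights of $\K_{|F_i}$ lie in }(c_i,\,c_i+\eta_i]\,,
\end{equation}
whereas $\la\sigma,\nabla_i\ra=[c_i,c_i+\eta_i]$.

\begin{proof}[Proof of Theorem \ref{thm:K}(a)]
It remains to identify an envelope $\alpha$ of a generic slope with $[\K]$.
The minimum of $\sigma$ on $\nabla_i$ is attained only at $\nu_i$. Either this
point is not integral or $\alpha_{|F_i}=0$. So $\alpha$ satisfies
\eqref{eq:interval} as well.

Suppose that $\alpha-[\K]$ vanishes on $U_{i-1}$. On $U_i$ it is a push-forward
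from $X_i^+$, so its restriction to $F_i$ has the form $\beta\cdot eu(N_i^-)$.
The two extreme $\sigma$-components of $eu(N_i^-)$ are units. If $\beta\ne0$,
then the product has two weights at a distance at least $\eta_i$, contrary to
\eqref{eq:interval}. Hence the difference vanishes on $U_i$.
\end{proof}

The remaining directions are controlled by convexity.

\begin{lemma}\label{lem:convex}
Let $\F$ be an $\A$-equivariant bounded coherent complex on $N$. Assume that
\begin{enumerate}
\item[(i)] the $\sigma$-weights of the fibre $\F_0$ lie in $(c_i,c_i+\eta_i]$,
\item[(ii)] for every cocharacter $\lambda$ and every $y\in N^\lambda\setminus0$
the $\lambda$-weights of $\F_y$ are at most $h_{\nabla_i}(\lambda)$.
\end{enumerate}
Then all the weights of $\F_0$ belong to $\nabla_i$.
\end{lemma}

\begin{proof}
We may assume $\F_0\neq0$. Let $Q$ be the convex hull of its weights and let
$g=h_Q-h_{\nabla_i}$. Suppose that $g(\lambda)>0$ for a rational $\lambda$.

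The function $r\mapsto g(\lambda+r\sigma)$ is piecewise linear with rational
break points. By (i) we have $g(-\sigma)<0$ and $g(\sigma)\le0$. So this
function tends to $-\infty$ as $r\to-\infty$, and it is nonincreasing for
$r\gg0$. Let $r_0$ be the smallest point where its maximum is attained. The
slope drops strictly at $r_0$. Replace $\lambda$ by a positive integral
multiple of $\lambda+r_0\sigma$ which is a cocharacter. We still have
$g(\lambda)>0$.

For any polytope, the jump of the slope of $r\mapsto h(\lambda+r\sigma)$ at
$r=0$ is the $\sigma$-width of the face on which $\lambda$ is maximal. For
$\nabla_i$ this width is $\eta'=-\la\sigma,\det N^\lambda\ra$. We conclude that
the corresponding face of $Q$ has $\sigma$-width less than $\eta'$.

On the other hand, let $\F'$ be the summand of $\F_{|N^\lambda}$ of
$\lambda$-weight $h_Q(\lambda)$. It is nonzero, and by (ii) it is supported at
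the origin. Hence its cohomology $H$ has finite dimension. Let $d_1\le d_2$ be
the extreme $\sigma$-weights of $H$. The Koszul spectral sequence for the fibre
$\F'_0$ starts with $H\otimes\bigwedge^\bullet(N^\lambda)^*$. The weight $d_1$
occurs only in exterior degree zero, and $d_2+\eta'$ only in the top exterior
degree. Neither can cancel. So the face of $Q$ has $\sigma$-width at least
$\eta'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}(b)]
For $i<0$ the restriction is zero, and for $i=0$ we use the Koszul resolution
of $\O_\Gamma$. Let $i\ge1$ and assume the claim for all $j<i$. We apply Lemma
\ref{lem:convex} to $\K_{|N}$. Condition (i) is \eqref{eq:interval}.

To check (ii), take $y\in N^\lambda\setminus0$ with $\K_y\ne0$. By the support
axiom $f'=\lim_{t\to0}t\cdot y$ exists, and it lies in some $F_j$ with
$0\le j<i$. Every $\lambda$-isotypic summand of $\K_{|X^\lambda}$ has a closed
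invariant support. Hence each $\lambda$-weight of $\K_y$ occurs in $\K_{f'}$.
By the inductive assumption and $(\ast)$ it is at most
$h_{\nabla_j}(\lambda)\le h_{\nabla_i}(\lambda)$.
\end{proof}

The formula also shows what happens when the slope crosses a wall. Assume that
$X^\A$ is finite, and denote by $\Stab^s(F)$ the class $[\K]$ for
$\Gamma=X_F^+$. The broken orbits from $F_0$ to $F_i$ form the proper stack
$$\mathcal T_i=[(\M_{i-1}\times_X(X_i^-\setminus F_i))/\C^*]\,.$$

\begin{corollary}\label{cor:wall}
For a small $\varepsilon>0$ we have
$$\Stab^{s+\varepsilon L}(F_0)=\Stab^s(F_0)
+\sum_{i\ge1,\;c_i\in\Z}\chi_i\cdot\Stab^s(F_i)\,,$$
where $\chi_i=\chi\big(\mathcal T_i,\,
\O^\vir(\sum_{j\le i}\lfloor-c_j\rfloor D_j)\big)\in K_\T(pt)$.
\end{corollary}

\begin{proof}
The perturbation replaces $k_j$ by $k'_j=\lfloor-c_j\rfloor$. This is $k_j+1$
if $c_j\in\Z$, and $k_j$ otherwise. Change the indices in Lemma
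\ref{lem:compose} one at a time, starting from $j=1$. The exact sequence of
the divisor $D_i\subset B_i$ gives
$$[\Phi_{i,k}\G]-[\Phi_{i,k-1}\G]
=[R\Gamma(X_i^-\setminus F_i,\G)_{-k}]\cdot[\O_{X_i^+}]\,.$$
For $k=k_i'=-c_i$ and
$\G=\Phi_{i-1,k'_{i-1}}\cdots\Phi_{1,k'_1}(\O_\Gamma)$ the coefficient is
$\chi_i$. It has $\sigma$-weight $c_i$, hence
$q_j^*\chi_i=\chi_i\cdot\O(c_iD_j)$ for $j>i$. Moving $\chi_i$ to the front
turns $k_j$ into $\lceil c_i-c_j\rceil-1$. These are the indices which define
$\Stab^s(F_i)$.
\end{proof}

\section{Elliptic classes of cells}

Let $M$ be a connected projective $\A$-manifold with finitely many fixed points
$e_j$, and let $X=T^*M$. The set $X_j^+$ is the conormal bundle of the cell
$M_j^+$. Our standing assumption that $X^+$ is closed means that the cells form
a stratification satisfying Whitney's condition A \cite[\S6]{KW}. It holds
whenever the cells are orbits of an algebraic group, for example for smooth
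Schubert varieties.

Let $L_1,\dots,L_r$ be a basis of $Pic(M)$, linearized to have weight zero at
$e_0$. We take $\T=\A\times\C^*\times(\C^*)^r$. The second factor scales the
fibres with weight $h$, and the third carries the K\"ahler variables
$\zeta_j$. Writing $T_i^\pm=T_{e_i}M_i^\pm$ we have
$$N_i^-=T_i^-\oplus\C_h\otimes(T_i^+)^*.$$
The attractive bundle of the polarization $TM$, normalized at $e_0$, is
$\cS=\Theta(V)$ with
$$V=TM+\C_h\otimes(T_0^+)^*-T_0^++\sum\nolimits_j(L_j-1)(\C_{\zeta_j}-1)\,.$$
Indeed $V_{|e_0}=N_0^-$. Let $\Stab$ be the elliptic envelope of $X_0^+$. We
regard its restrictions $S_i=\Stab_{|e_i}$ as quasi-periodic meromorphic
functions on $\mathfrak t$. They determine $\Stab$, because every $M^\xi$ is
paved by cells.

\subsection{Definition of the class}
Let $n=\dim M_0^+$. Let $f:Y\to M$ be an equivariant projective resolution of
$\overline{M_0^+}$ which is an isomorphism over the cell, and whose boundary
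$\partial Y=\sum Y_k$ has simple normal crossings. The cell is an affine space.
So it has a nowhere vanishing $n$-form $\omega$, and each $L_j$ has a nowhere
vanishing invariant section $v_j$ on it. These are unique up to scalars. Set
$$a_k=1+{\rm ord}_{Y_k}\omega\,,\qquad m_{jk}={\rm ord}_{Y_k}v_j\,,\qquad
\beta_k=\sum\nolimits_jm_{jk}\zeta_j-a_kh\,.$$

For an ample bundle the order along every $Y_k$ is positive. Indeed, a power of
the bundle has an eigensection on $M$ which is nonzero at $e_0$. The locus
where it does not vanish is affine, so it contains the cell as a closed subset
and misses the boundary. In particular $\beta_k\ne0$.

\begin{definition}
The elliptic class of the cell $M_0^+$ is the collection of functions
\begin{equation}\label{eq:BL}
\mathcal E_i=\vt(T_{e_i}M)\sum_C\int_C\frac{\ct(TC)}{\vt(TY)}\,
\vt\big(\C_h\otimes\Omega_Y^1(\log\partial Y)\big)
\prod_k\frac{\vt(Y_k+\beta_k)}{\vt(\beta_k)}\,.
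\end{equation}
Here $C$ runs through the components of $Y^\A$ lying over $e_i$, and $\vt$ of a
bundle is the product over its equivariant Chern roots.
\end{definition}

This is the Borisov--Libgober class. Substitute $\zeta_j=-\lambda_jh$, where
$\sum\lambda_jL_j$ is a sufficiently ample rational class. Then
$\beta_k=-\alpha_kh$ with $\alpha_k>0$, and
$$K_Y+\sum\nolimits_k(1-\alpha_k)Y_k
=-f^*\sum\nolimits_j\lambda_j\,{\rm div}(v_j)\,.$$
So $(Y,\sum(1-\alpha_k)Y_k)$ is the crepant pull-back of a Kawamata
log-terminal pair on the normalization of $\overline{M_0^+}$, negative
coefficients being allowed. This pair does not depend on $Y$, and its localized
elliptic class is $\mathcal E_i/(\vt(h)^n\vt(T_{e_i}M))$. The elliptic class of
such a pair is independent of the resolution by \cite{BL}; see \cite{Wa} and
\cite[\S2]{RW} for the equivariant version. By analytic continuation in
$\lambda$ the functions $\mathcal E_i$ do not depend on $Y$.

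\begin{theorem}\label{thm:cot}
$S_i=\mathcal E_i$ for every fixed point $e_i$.
\end{theorem}

\subsection{Choice of the resolution}

\begin{lemma}\label{lem:resolution}
The resolution can be chosen so that at every point of $f^{-1}(e_i)$ the
composition $T_Y(-\log\partial Y)\to T_{e_i}M\to T_i^+$ is surjective.
\end{lemma}

\begin{proof}
First, $M_j^+$ is transverse to $M_i^-$ for all $i,j$. Otherwise some line of
covectors is conormal to both. Its limit as $t\to\infty$ is a line in
$T^*_{e_i}M$ which annihilates $T_i^-$. Since $X^+$ is closed, this line lies in
$X^+$, so it annihilates $T_i^+$ too. This is impossible.

Now let $\M_i$ denote the stacks of broken orbits of $M$ itself, with
$\Gamma=M_0^+$. We claim that $\M_i$ is smooth, that its boundary has simple
normal crossings, and that each open boundary stratum $Z$ is mapped
submersively to a cell. Assume this for $\M_{i-1}$. The map
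$y:P_i\to U_{i-1}$ is a submersion for $t\ne0$, and it maps $\{t=0\}$
submersively to $M_i^-\setminus e_i$. Hence each stratum of
$\M_{i-1}\times P_i$ is transverse to the diagonal of $U_{i-1}$. So
\eqref{eq:step} is smooth with a normal crossing boundary. The new strata are
$$M_i^+\times\big[(Z\times_M(M_i^-\setminus e_i))/\C^*\big]\,,$$
and $\ev_i$ is the first projection. This proves the claim.

The coarse space of $\M=\M_m$ is projective. Indeed, by \eqref{eq:step} the
divisor $-\sum n_iD_i$ is ample relative to $M$ for
$0<n_1\ll\dots\ll n_m$. Let $Y$ be a log resolution of the coarse space and its
boundary which commutes with smooth morphisms \cite[Theorems 3.35, 3.36]{Ko}.
It is equivariant and it does not change the cell.

Take a point of $\M$ over $e_i$, with stabilizer $H$. Let $d=\dim T_i^+$.
Choose a map $\phi$ from a neighbourhood of $e_i$ to $\C^d$ whose differential
at $e_i$ is the projection to $T_i^+$. The components of $\phi\circ\ev$ are
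$H$-invariant. By the claim, together with the equations of the boundary they
are part of a system of $H$-eigencoordinates on an orbifold chart. Thus the
coarse space with its boundary is \'etale locally a product with $\C^d$, and
$\phi\circ\ev$ is the projection. By functoriality the same is true for
$(Y,\partial Y)$ and $\phi\circ f$.
\end{proof}

\subsection{Comparison with the stable envelope}\label{sec:comparison}

\begin{proof}[Proof of Theorem \ref{thm:cot}]
We use the resolution of Lemma \ref{lem:resolution}. Both sides vanish for
$i<0$, and both equal $\vt(N_0^-)$ for $i=0$. Let $i\ge1$ and assume the
equality for all $j<i$. We will apply Lemma \ref{lem:vanish} to
$$\delta=(\mathcal E_i-S_i)/\vt(N_i^-)\,.$$

{\it Quasi-periodicity.} Formula \eqref{eq:BL} reads
$\mathcal E_i=\sum_C\int_C\ct(TC)\,\vt(W)$, where
$$W=f^*TM-TY+\C_h\otimes\Omega_Y^1(\log\partial Y)
+\sum\nolimits_k(\O(Y_k)-1)\,\C_{\beta_k}\,.$$
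Equivariantly we have
\begin{gather*}
\Omega^1_Y(\log\partial Y)=\Omega^1_Y+\sum\nolimits_k(1-\O(-Y_k))\,,\\
c_1(K_Y+\partial Y)=\sum\nolimits_ka_kY_k-c_1(T_0^+)\,,\qquad
c_1(f^*L_j)=\sum\nolimits_km_{jk}Y_k\,.
\end{gather*}
It follows that
\begin{align*}
2\,ch_2(W-f^*TM)&=nh^2+2h\,c_1(K_Y+\partial Y)+2\sum\nolimits_k\beta_kY_k\\
&=nh^2-2h\,c_1(T_0^+)+2\sum\nolimits_j\zeta_j\,c_1(f^*L_j)\,.
\end{align*}
Comparing with $V$, and computing $c_1$ in the same way, we obtain
\begin{equation}\label{eq:anomaly}
ch_2(W-f^*V)=0\,,\qquad c_1(W-f^*V)=2\sum\nolimits_ka_kY_k\,.
\end{equation}
For integers $k,l$ we have
$\vt(x+k+l\tau)=(-1)^{k+l}e^{-\pi\sqrt{-1}(l^2\tau+2lx)}\vt(x)$. Hence the
factors of automorphy of a product of theta functions, signs included, depend
only on the sum of the squares of the arguments. By \eqref{eq:anomaly},
$\mathcal E_i$ is a meromorphic section of $\Theta(V_{|e_i})$. So $\delta$ is a
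meromorphic section of $\cS_i$.
\smallskip

{\it The factor $\vt(\C_h\otimes(T_i^+)^*)$.} By Lemma \ref{lem:resolution},
$(T_i^+)^*$ is a subbundle of $\Omega_Y^1(\log\partial Y)$ on each $C$. So this
factor can be pulled out of the numerator of \eqref{eq:BL}. It also divides
$S_i$. Indeed, the subspace $(T_i^+)^*\subset T_{e_i}^*M$ meets $X^+$ only at
the origin, and so the restriction of $\Stab$ to it is supported there.

Let $\Omega'\subset\Omega$ be the set where all the $\beta_k$ are nonzero in
$E$. It is $\sigma(E)$-invariant. We have shown that over $\Omega'$ the poles
of $\delta$ can lie only on the hyperplanes $\{w=\ell\}\subset\mathfrak t$,
where $w\ne0$ is a character of $\A$ and $\ell\in\Lambda$.
\smallskip

{\it The remaining poles.} Let $\xi$ be a very general point of such a
hyperplane. Every character $\chi$ of $\T$ with $\chi(\xi)\in\Lambda$ is a
rational multiple of $w$. So all these values $\chi(\xi)$ lie in $\Z\ell_0$ for
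one primitive period $\ell_0\in\Lambda$. Using a basis of $\Lambda$ which
begins with $\ell_0$ we can write
\begin{equation}\label{eq:periodic}
\vt(x)=e^{cx^2+\pi\sqrt{-1}\,x/\ell_0}\,\theta(x)
\end{equation}
with a constant $c$ and an $\ell_0$-periodic function $\theta$.

For a virtual bundle $R$ on a fixed component let $\rho(R)$ be the germ of
$\vt(R)$ at $\xi$ divided by $\ct(R^\xi)$. The division is performed root by
root, so $\rho(R)$ is invertible. We claim that the germs $\rho(W-f^*V)$, on
all the components of $Y^\A$, are restrictions of a single class
$\epsilon\in H_\xi(Y)$.

By \eqref{eq:anomaly} and \eqref{eq:periodic} we may replace $\vt$ by $\theta$
at the cost of the factor $\prod_k\exp(2\pi\sqrt{-1}\,a_kY_k/\ell_0)$. After
that only $\ell_0$-periodic functions are evaluated at $\xi$. On a component of
$Y^\xi$ every bundle splits into $\T_\xi$-eigenbundles. Extend the character of
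an eigenbundle to a character $\chi$ of $\T$. The number $\chi(\xi)$ is well
defined modulo $\ell_0$, and it is congruent to the value at $\xi$ of every
weight of this eigenbundle on a fixed component. Evaluating our periodic
functions at $\chi(\xi)$ plus the equivariant Chern roots gives the class
$\epsilon$.

The summands of $W$ which involve $h$ or $\beta_k$ have no $\T_\xi$-fixed
part, so $W^\xi=f^*TM^\xi-TY^\xi$. The localization formula for
$f:Y^\xi\to M^\xi$ gives
$$\mathcal E_j=\rho(V_{|e_j})\cdot(f_*\epsilon)_{|e_j}\qquad\text{for all }j\,.$$
By \S\ref{sec:ell} we also have
$S_j=\rho(V_{|e_j})\cdot(\Stab_\xi)_{|e_j}$. Hence the class
$f_*\epsilon-\Stab_\xi\in H_\xi(M)$ vanishes at $e_j$ for $j<i$. The variety
$M^\xi\cap U_{i-1}$ is paved by cells centred at these points, so the class
vanishes on it. By the Gysin sequence its value at $e_i$ is divisible by
$\ct((T_i^-)^\xi)$. Therefore $\delta$ is holomorphic at $\xi$.
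\smallskip

We conclude that $\delta$ is a regular section of $\cS_i$ over $\Omega'$. By
Lemma \ref{lem:vanish} it is zero.
\end{proof}

\begin{thebibliography}{AMSS}

\bibitem[AO]{AO} M.~Aganagic, A.~Okounkov, {\it Elliptic stable envelopes},
J. Amer. Math. Soc. 34 (2021).

\bibitem[AMSS]{AMSS} P.~Aluffi, L.~Mihalcea, J.~Sch\"urmann, C.~Su,
{\it Motivic Chern classes of Schubert cells, Hecke algebras, and applications
to Casselman's problem}, arXiv:1902.10101.

\bibitem[BDF]{BDF} M.~Ballard, C.~Diemer, D.~Favero,
{\it Kernels from compactifications}, arXiv:1710.01418.

\bibitem[BFK]{BFK} M.~Ballard, D.~Favero, L.~Katzarkov, {\it Variation of
geometric invariant theory quotients and derived categories},
J. Reine Angew. Math. 746 (2019).

\bibitem[BB]{BB} A.~Bia{\l}ynicki-Birula, {\it Some theorems on actions of
algebraic groups}, Ann. of Math. 98 (1973).

\bibitem[BL]{BL} L.~Borisov, A.~Libgober, {\it Elliptic genera of singular
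varieties}, Duke Math. J. 116 (2003); {\it McKay correspondence for elliptic
genera}, Ann. of Math. 161 (2005).

\bibitem[COZZ]{COZZ} Y.~Cao, A.~Okounkov, Y.~Zhou, Z.~Zhou,
{\it Stable envelopes for critical loci}, arXiv:2512.23929.

\bibitem[CIJS]{CIJS} T.~Coates, H.~Iritani, Y.~Jiang, E.~Segal,
{\it K-theoretic and categorical properties of toric Deligne--Mumford stacks},
arXiv:1410.0027.

\bibitem[DG]{DG} V.~Drinfeld, D.~Gaitsgory, {\it On a theorem of Braden},
Transform. Groups 19 (2014).

\bibitem[FRW]{FRW} L.~Feh\'er, R.~Rim\'anyi, A.~Weber, {\it Motivic Chern
classes and K-theoretic stable envelopes}, arXiv:1802.01503.

\bibitem[Fu]{Fu} W.~Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Ga]{Ga} N.~Ganter, {\it The elliptic Weyl character formula},
Compos. Math. 150 (2014).

\bibitem[Gr]{Gr} I.~Grojnowski, {\it Delocalised equivariant elliptic
cohomology}, in: Elliptic cohomology, London Math. Soc. Lecture Note Ser. 342,
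2007.

\bibitem[HL]{HL} D.~Halpern-Leistner, {\it The derived category of a GIT
quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem[HLS]{HLS} D.~Halpern-Leistner, S.~Sam, {\it Combinatorial
constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Kn]{Kn} A.~Knutson, {\it Stable map quotients (and orbifold log
resolutions) of Richardson varieties}, arXiv:2505.09905.

\bibitem[Ko]{Ko} J.~Koll\'ar, {\it Lectures on resolution of singularities},
Ann. of Math. Studies 166, 2007.

\bibitem[KW]{KW} J.~Koncki, A.~Weber, {\it Twisted motivic Chern class and
stable envelopes}, arXiv:2101.12515.

\bibitem[KRW]{KRW} S.~Kumar, R.~Rim\'anyi, A.~Weber, {\it Elliptic classes of
Schubert varieties}, arXiv:1910.02313.

\bibitem[Liu]{Liu} K.~Liu, {\it On elliptic genera and theta-functions},
Topology 35 (1996).

\bibitem[MO]{MO} D.~Maulik, A.~Okounkov, {\it Quantum groups and quantum
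cohomology}, Ast\'erisque 408 (2019).

\bibitem[O1]{O1} A.~Okounkov, {\it Lectures on K-theoretic computations in
enumerative geometry}, IAS/Park City Math. Ser. 24, 2017.

\bibitem[O2]{O2} A.~Okounkov, {\it Inductive construction of stable
envelopes}, arXiv:2007.09094.

\bibitem[Or]{Or} D.~Orlov, {\it Derived categories of coherent sheaves and
triangulated categories of singularities}, Progr. Math. 270, 2009.

\bibitem[RW]{RW} R.~Rim\'anyi, A.~Weber, {\it Elliptic classes of Schubert
varieties via Bott--Samelson resolution}, arXiv:1904.10852.

\bibitem[\v SV]{SV} \v S.~\v Spenko, M.~Van den Bergh, {\it Non-commutative
resolutions of quotient singularities for reductive groups},
Invent. Math. 210 (2017).

\bibitem[Wa]{Wa} R.~Waelder, {\it Equivariant elliptic genera and local McKay
correspondences}, Asian J. Math. 12 (2008).

\end{thebibliography}
\end{document}
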